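\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand*{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{conjecture}[maintheorem]{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathfrak{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\newword}[1]{\textit{#1}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\F}{F}

\begin{document}

\title{A Boone--Higman theorem for actions on the Cantor set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
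We determine which finitely generated groups of homeomorphisms of the Cantor set lie in a finitely presented simple group of homeomorphisms containing a conjugate of Thompson's group~$V$. Up to conjugacy, they are the groups for which one can compute images of clopen sets and decide whether an element is the identity on a clopen set. This extends the Boone--Higman embedding theorem from groups to actions, and gives an independent proof of that theorem. For example, the group of all rational homeomorphisms lies in a finitely presented simple group acting on the same Cantor set, and so does the group of all reversible cellular automata on a full shift.
\end{abstract}

\maketitle

\section*{Introduction}

Finitely generated subgroups of finitely presented simple groups have solvable word problem~\cite{kuznetsov}, and Boone and Higman conjectured the converse~\cite{boonehigman}. For fifty years, most progress came from enlarging a well-chosen action on the Cantor set $\C=\{0,1\}^\omega$. Scott~\cite{scott} and R\"over~\cite{roever} started from actions on rooted trees, and Belk, Bleak, Matucci, and Zaremsky~\cite{hyperbolic} from boundary actions of hyperbolic groups. The twisted Brin--Thompson groups $SV_G$ of Belk and Zaremsky~\cite{belkzaremsky} enlarge the action of a permutation group $G$ on a Cantor cube~$\C^S$. In each case, finite presentability depends on some special finiteness in the given action. See~\cite{survey} for a survey.

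The conjecture was recently proved by OpenAI~\cite{openai1}, who also obtained simple overgroups of type~$\F_\infty$~\cite{openai2}. Those theorems concern abstract groups. In this paper we answer the question behind the older constructions: which \emph{actions} can be enlarged to finitely presented simple groups?

Call a countable group $G\le\Homeo(\C)$ \newword{decidable} if, for some finite or infinite sequence of generators, there are algorithms that take a word $w$ and a clopen set $U$ and
\begin{enumerate}
\item[(D1)] compute the clopen set $w(U)$, and\smallskip
\item[(D2)] decide whether $w$ is the identity on $U$.
\end{enumerate}
Our main result says that nothing more is needed.

\begin{maintheorem}\label{thm:main}
For a finitely generated group $G\le\Homeo(\C)$, the following are equivalent:
\begin{enumerate}
\item $G$ is conjugate in $\Homeo(\C)$ to a decidable group.\smallskip
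\item $G$ lies in a finitely presented simple subgroup of\/ $\Homeo(\C)$ that contains a conjugate of Thompson's group~$V$.
\end{enumerate}
The implication from \textup{(1)} to \textup{(2)} holds for every countable group $G\le\Homeo(\C)$.
\end{maintheorem}

The simple group acts on the original space and extends the original action. We do not pass to an extension of the action or add points to the space.

In two common situations, decidability has a simpler description.

\begin{maincorollary}\label{cor:simple}
Let $G\le\Homeo(\C)$ be finitely generated.
\begin{enumerate}
\item If $G$ contains $V$, then $G$ lies in a finitely presented simple subgroup of\/ $\Homeo(\C)$ if and only if its word problem is solvable.\smallskip
\item If $G$ acts topologically freely, then condition \textup{(2)} of Theorem~\ref{thm:main} holds if and only if $G$ has solvable word problem and some conjugate of $G$ satisfies \textup{(D1)}.
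\end{enumerate}
\end{maincorollary}
\begin{proof}
For the first part, combine Theorem~\ref{thm:main} with Lemma~\ref{lem:converse}. For a topologically free action, (D2) is the word problem.
\end{proof}

For instance, every computable minimal homeomorphism of $\C$ is an element of a finitely presented simple group of homeomorphisms. Since an infinite group $G$ with solvable word problem acts computably and topologically freely on $\{0,1\}^G$, we also recover the theorem of~\cite{openai1}. Our proof uses nothing from \cite{openai1,openai2}.

Theorem~\ref{thm:main} applies to some familiar large groups of homeomorphisms in their entirety.

\begin{maincorollary}
Each of the following lies in a finitely presented simple group of homeomorphisms of the space on which it acts:
\begin{enumerate}
\item the rational group of Grigorchuk, Nekrashevych, and Sushchanskii~\cite{gns}, which consists of all homeomorphisms of\/ $\C$ defined by finite asynchronous transducers;\smallskip
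\item the group of all reversible cellular automata on $\{1,\dots,n\}^{\Z^d}$, for $n\ge2$ and $d\ge1$;\smallskip
\item the twisted Brin--Thompson group $SV_G$, whenever $G$ is finitely generated with solvable word problem and acts faithfully and computably on~$S$.
\end{enumerate}
\end{maincorollary}
\begin{proof}
The elements are described by transducers, local rules, and finite tables of bricks and twists, respectively. In each case one can compose descriptions, compute preimages of clopen sets, and test whether a description gives the identity on a clopen set. One can therefore enumerate the mutually inverse pairs of descriptions, and the group is decidable.
\end{proof}

Here is an outline of the proof. In Section~\ref{sec:generic} we put $G$ in general position with respect to $V$ and three other fixed groups. In Section~\ref{sec:multiplier} we enlarge the result to a finitely generated decidable simple group $\Gamma$ with finite Schur multiplier. The main step is in Section~\ref{sec:presentation}, where we add new germs along a single orbit. The new group of germs is a small cancellation group $T=K\rtimes F_2$ with $K$ finitely generated. The finitely many relations of $T$ impose infinitely many relations on $K$, and we arrange for these to imply all the relations of~$\Gamma$.

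Adding germs along an orbit is a construction studied by Belk, Hyde, and Matucci~\cite{germs}, who deduce finiteness properties of the extension from those of the base group and of the germs. Here the base group need not be finitely presented, and the germs are chosen to make up for this. The construction of $T$ uses theorems of Higman~\cite{higman}, Mihailova~\cite{mihailova}, and Rips~\cite{rips}. Although $T$ depends on $\Gamma$, it must also embed in~$\Gamma$. A twisted Brin--Thompson group removes this circularity, since it contains every finitely presented $C'(1/6)$ group and can be put into $\Gamma$ beforehand.

Our result has two limitations. We do not classify the subgroups of finitely presented simple groups of homeomorphisms that contain no conjugate of~$V$. We also obtain only finite presentability, so we do not recover~\cite{openai2}. We expect the common strengthening to hold.

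\begin{conjecture}
Every decidable group lies in a simple subgroup of\/ $\Homeo(\C)$ of type\/~$\F_\infty$.
\end{conjecture}

\section{Full groups}\label{sec:full}

Groups act on the left, $[g,h]=ghg^{-1}h^{-1}$, and $F(S)$ is the free group on~$S$. For $\Gamma\le\Homeo(\C)$ and a clopen set $U$, let $\Gamma(U)$ be the subgroup of elements that are the identity outside~$U$. The \newword{germ group} $[\Gamma]_x$ is the stabilizer of $x$ modulo the elements that are the identity near~$x$.

A \newword{prefix map} is a homeomorphism between clopen sets that is given by finitely many prefix replacements $\alpha x\mapsto\beta x$ between cones $\alpha\C$ and~$\beta\C$. Any two non-empty clopen sets are related by a prefix map, and $V$ is the group of prefix maps $\C\to\C$.

A map is \newword{locally in $\Gamma$ at $x$} if it agrees near $x$ with an element of~$\Gamma$. We call $\Gamma$ \newword{full} if it contains $V$ and contains every homeomorphism that is locally in $\Gamma$ at all points. (Requiring $V\le\Gamma$ is not standard, but is convenient here.) If $\Gamma$ is full, a prefix map $\C\to U$ induces an isomorphism $\Gamma\to\Gamma(U)$. We call the image of $\gamma$ a \newword{copy} of $\gamma$ in~$U$. The subgroups $\Gamma(U)$ with $U$ non-empty and proper are all conjugate under~$V$.

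The complex in the next proof is a relative of the complexes of embeddings used by Szymik and Wahl~\cite{szymikwahl}.

\begin{lemma}\label{lem:amalgam}
Let\/ $\Gamma$ be full.
\begin{enumerate}
\item If $U$ and $U'$ are clopen sets that intersect, then\/ $\Gamma(U)$ and\/ $\Gamma(U')$ generate\/ $\Gamma(U\cup U')$.\smallskip
\item Let $U_1,U_2,U_3$ be disjoint non-empty clopen sets that do not cover\/ $\C$, and let\/ $\Gamma_i=\Gamma(\C\setminus U_i)$. Any three homomorphisms\/ $\Gamma_i\to Q$ that agree on the pairwise intersections extend to a homomorphism\/ $\Gamma\to Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) we may assume that $U\cup U'=\C$ and that both sets are proper. Let $U_1,U_2$ be their complements, and define $\Gamma_1,\Gamma_2$ as in~(2). In either case, consider the nerve of the covering of $\Gamma$ by the cosets~$\gamma\Gamma_i$. Statement (1) is equivalent to connectedness of the nerve, and (2) follows if the nerve is connected and simply connected \cite{abelsholz}.

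Identify $\gamma\Gamma_i$ with the restriction of $\gamma$ to $U_i$, and call this a \newword{chart of type~$i$}. Since $\Gamma$ is full, partial maps can be extended by prefix maps. So the charts of type $i$ are the non-surjective embeddings $U_i\to\C$ that are locally in~$\Gamma$. Charts of distinct types span a simplex exactly when their images are disjoint and do not cover~$\C$. We can \newword{shrink} a chart $e$ to a chart $e'$ of the same type whose image is any non-empty clopen subset of the image of~$e$. The link of $e'$ then contains the link of~$e$.

With two types, $e$ and $e'$ have a common neighbor. After shrinking two given charts, we can find an edge whose charts have small images disjoint from both. Each shrunken chart is adjacent to an end of this edge, so the nerve is connected. With three types, the same argument shows that the nerve and its vertex links are connected.

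Now take an edge loop, and a vertex $e$ on it. Its two neighbors on the loop are joined by a path in the link of $e$, and this path also lies in the link of~$e'$. Hence shrinking $e$ does not change the free homotopy class. We may therefore assume that the images of the charts on the loop do not cover~$\C$. Choose a triangle $f_1,f_2,f_3$, with $f_i$ of type $i$, whose images lie in the remaining set and do not fill it. Each edge of the loop spans a triangle with the $f_i$ of the missing type, and each vertex spans a triangle with the two $f_i$ of the other types. These triangles push the loop into the triangle $f_1,f_2,f_3$.
\end{proof}

\begin{corollary}\label{cor:fullsimple}
A full group\/ $\Gamma$ is generated by the $V$-conjugates of\/ $\Gamma(U)$, for any non-empty clopen set~$U$. If\/ $\Gamma$ is perfect then it is simple.
\end{corollary}
\begin{proof}
The first claim follows from Lemma~\ref{lem:amalgam}(1). Given $g\ne1$, choose $U$ with $gU\cap U=\emptyset$. For $a,b\in\Gamma(U)$ we have $[[g,a],b]=[a^{-1},b]$. Since $\Gamma(U)\cong\Gamma$ is perfect, it lies in the normal closure of~$g$.
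\end{proof}

\section{Decidable groups}\label{sec:decidable}

Finitely generated subgroups of decidable groups are decidable. If a decidable group contains $V$, then the smallest full group containing it is decidable: enumerate its elements as finite tables of clopen sets and words. In a decidable full group, such a table can be converted into a word by searching.

\begin{lemma}\label{lem:converse}
If $V\le G\le\Homeo(\C)$ and $G$ is finitely generated with solvable word problem, then $G$ is decidable.
\end{lemma}
\begin{proof}
Given $U$, we can compute a finite generating set for~$V(U)$. An element that commutes with $V(U)$ preserves every cone in $U$, since each such cone is the support of an element of~$V(U)$. So an element is the identity on $U$ if and only if it commutes with $V(U)$, which gives~(D2). It follows that $gU\cap U'=\emptyset$ if and only if $gV(U)g^{-1}$ commutes with~$V(U')$. This can be decided, so we can find $gU$ by searching.
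\end{proof}

Finitely presented simple groups have solvable word problem, so this proves that (2) implies (1) in Theorem~\ref{thm:main}.

\subsection*{Local relations}
A \newword{local relation} is a pair $(r,U)$ such that the word $r$ is the identity on the clopen set~$U$. At a point $x$, it permits us to pass between the words $uv$ and $urv$ whenever $v(x)\in U$. Free reduction and its inverse are always permitted. A set of local relations is \newword{complete} if, whenever $w$ is the identity near $x$, moves permitted at $x$ take $w$ to the empty word.

\begin{lemma}\label{lem:local}
A group that satisfies \textup{(D1)} and has a recursively enumerable complete set of local relations is decidable.
\end{lemma}
\begin{proof}
A finite sequence of moves is permitted on a clopen set, which we can compute. By compactness, $w$ is the identity on $U$ if and only if $U$ is covered by the sets belonging to finitely many reductions of $w$ to the empty word. Otherwise $w$ moves some cone in $U$ off itself. Search for both kinds of witness.
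\end{proof}

\subsection*{Three fixed groups}
An action of a group on $\N=\{0,1,\dots\}$ gives an action on $\C$ that permutes the \newword{cells} $1^{n+1}0\,\C$ by prefix replacement, and fixes $1^\omega$ and each point of~$0\,\C$. We call this a \newword{cell action}. It is decidable if the group is finitely generated with solvable word problem, acts computably on $\N$, and has no non-trivial element that moves only finitely many integers.

\begin{example}\label{ex:H}
Let $H=F_2$, with the cell action coming from left multiplication on~$H$. The germ group at $1^\omega$ is~$H$.
\end{example}

\begin{example}\label{ex:P}
Let $P=F_2\times F_2$, and give $P\times P$ the cell action coming from the action $(u,v)\cdot z=uzv^{-1}$ on~$P$. Let $W$ be the cell indexed by~$1\in P$. Then $(u,v)$ is the identity on $W$ if $u=v$, and moves $W$ off itself otherwise.
\end{example}

\begin{example}\label{ex:D}
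Let $D$ be the twisted Brin--Thompson group of $\Z$ acting on itself, and identify $\C^\Z$ computably with~$\C$. This group is decidable. It contains every virtually special group \cite{raags,belkzaremsky}, and hence every finitely presented $C'(1/6)$ group, by theorems of Wise~\cite{wise} and Agol~\cite{agol}.
\end{example}

\begin{remark}
Condition (D2) cannot be weakened to solvability of the word problem in Theorem~\ref{thm:main}. On $\Z\times\N$, let $a$ shift the first coordinate, let $b$ swap $(e,2n)$ and $(e,2n+1)$ when Turing machine number $e$ halts at step $n$, and let $c$ swap $(0,2n+1)$ and $(0,2n+2)$ for all~$n$. Then $[a^{-e}ba^e,c]=1$ if and only if machine $e$ never halts. Let $F_3$ act on one half of $\C$ by the resulting cell action, and on the other half by the cell action of left multiplication. This group satisfies (D1) and has solvable word problem, but no conjugate of it satisfies~(D2).
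\end{remark}

\section{Generic conjugates}\label{sec:generic}

In this section we combine decidable groups while controlling their germs. Call an orbit \newword{singular} if the germ groups at its points are non-trivial.

\begin{proposition}\label{prop:generic}
Let $A$ and $B$ be decidable. There is a conjugate $B'$ of $B$ such that\/ $\langle A,B'\rangle$ is decidable and has the following property. Each of its orbits contains at most one singular orbit of $A$ or $B'$ in total, and on such a singular orbit the germ groups of\/ $\langle A,B'\rangle$ are those of $A$ or $B'$, respectively.
\end{proposition}

We first need a way of avoiding thin sets.

\begin{lemma}\label{lem:avoid}
Let $U$ be a Cantor set, and let $Z\subseteq U\times U$ be a closed set containing no slice $\{x\}\times U$ or $U\times\{x\}$. Then some homeomorphism of $U$ has graph disjoint from~$Z$.
\end{lemma}
\begin{proof}
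By compactness there are a finite clopen partition $\{I_i\}$ of $U$ and non-empty clopen sets $J_i$ with $I_i\times J_i$ disjoint from~$Z$. Likewise there are a partition $\{J_j'\}$ and non-empty clopen sets $I_j'$ with $I_j'\times J_j'$ disjoint from~$Z$. Shrink the $J_i$ until they are disjoint and their union $J$ contains no~$J_j'$. Shrink the $I_j'$ until they are disjoint and their union $I'$ contains no~$I_i$. Now map each $I_i\setminus I'$ onto $J_i$ and each $I_j'$ onto $J_j'\setminus J$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
Let $A\times B$ act on $\Omega=\C\sqcup\C$, with $A$ acting on the first side and $B$ on the second. Regard $\theta\in\Homeo(\C)$ as a map from the second side to the first, and extend it to an involution $\Theta$ of~$\Omega$. Let $\mathcal T_\theta$ be the graph whose vertices are the orbits of $A\times B$, with an edge for each pair $\{x,\Theta x\}$. We will find a computable $\theta$ such that $\mathcal T_\theta$ is a forest with at most one singular vertex in each component.

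For $g\in A\times B$, let $Z_g$ be the boundary of its fixed set. This is closed and nowhere dense. By decidability we can enumerate clopen sets whose union is its complement. Consider data consisting of
\begin{itemize}
\item elements $g_1,\dots,g_{n-1}\in A\times B$, where $n\ge1$;
\item pairwise disjoint clopen sets $U_1,U_1',\dots,U_n,U_n'$, each in one side of $\Omega$;
\item a set $Z\subseteq\Omega\times\Omega$ of the form $\{(gx,x)\mid x\in\Omega\}$ or $Z_g\times Z_{g'}$.
\end{itemize}
Say that $\theta$ \newword{avoids} the data if there are no points $x_j\in U_j$ with $\Theta x_j\in U_j'$, $x_{j+1}=g_j\Theta x_j$, and $(x_1,\Theta x_n)\in Z$. An embedded cycle in $\mathcal T_\theta$ gives such points for some data, and so does an embedded path between two singular vertices. So it suffices to avoid all data.

Give $\Homeo(\C)$ the topology whose basic open sets prescribe the images of finitely many clopen sets. By compactness, if $\theta$ avoids given data, then this can be verified from finitely many such images. So the $\theta$ that avoid the data form a union of basic open sets, which we can enumerate uniformly in the data.

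This open set is dense. Fix any $\theta$ and let $U=U_1\cap\Theta U_1'$. Let $f$ be the map $x_1\mapsto\Theta x_n$, defined on the clopen set of $x_1\in U$ for which all the conditions $x_j\in U_j$ and $\Theta x_j\in U_j'$ hold. It is a homeomorphism onto a clopen set. The closed set $\{(x,x')\mid(x,fx')\in Z\}$ has nowhere dense slices. Applying Lemma~\ref{lem:avoid} to each piece of a fine partition of $U$, we get a homeomorphism $\kappa$ of $U$, arbitrarily close to the identity, with $(x,f\kappa x)\notin Z$ whenever $f\kappa x$ is defined. Replace $\Theta$ by $\Theta\kappa$ on $U$ and by $\kappa^{-1}\Theta$ on~$\Theta U$. This changes nothing on $U_2,\dots,U_n$, so the new homeomorphism avoids the data.

We can now choose nested non-empty basic open sets effectively, alternately avoiding the next data and specifying the image and preimage of the next clopen set. Their intersection is the required computable~$\theta$.

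Let $B'=\theta B\theta^{-1}$. The edges of $\mathcal T_\theta$ are now the points $x\in\C$, with $x$ joining $Ax$ to~$B'x$. Root each component at its singular vertex, if it has one, and arbitrarily otherwise. Let $x$ be an edge at a root, and let $w$ be a word that fixes~$x$. Using the local relations of $A$ and $B'$ at $x$, rewrite $w$ as an alternating product of elements of $A$ and $B'$, none of which is the identity near the point where it is applied. Each factor leads from one edge to another, possibly the same, through a vertex. Consider a factor whose vertex is farthest from the root. If this vertex is not the root, the factor enters and leaves by the edge pointing toward the root. It then fixes a point and has non-trivial germ there, so its vertex is singular, a contradiction. Hence the product is empty, or is a single non-trivial germ at the root.

This identifies the germ groups. Every point can be moved to an edge at a root, so it also shows that the local relations of $A$ and $B'$ together are complete. Lemma~\ref{lem:local} finishes the proof.
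\end{proof}

For $k\in\N$, let $u_k=0^k1$ and $q_k=u_k^\omega$. These points lie in distinct $V$-orbits, and $[V]_{q_k}$ is infinite cyclic, generated by the germ of $x\mapsto u_kx$. Start with $V$, apply Proposition~\ref{prop:generic} four times, and pass to the smallest full overgroup, which has the same orbits and germs. This gives the following.

\begin{corollary}\label{cor:base}
For every decidable group $G$, there is a decidable full group $L_0$ containing conjugates of $G$, $H$, $P\times P$, and~$D$, such that the following holds. If $p$ is the point corresponding to\/ $1^\omega$ in Example~\ref{ex:H}, then $p,q_0,q_1,\dots$ lie in distinct orbits, $[L_0]_p=H$, and\/ $[L_0]_{q_k}=[V]_{q_k}$ for all~$k$.\qed
\end{corollary}

From now on $H$, $P\times P$, $D$, and $W$ refer to these conjugated actions.

\section{Germ extensions}\label{sec:germs}

\begin{definition}
Let $\Gamma$ be full, and let $N_0\supset N_1\supset\cdots$ be proper clopen sets whose intersection is a point~$q$. Let $K$ be a group of homeomorphisms that are the identity outside $N_0$, preserve each $N_n$, and are locally in $\Gamma$ away from~$q$. Suppose that $K\to[K]_q$ is injective, and that $[K]_q$ is normalized by $[\Gamma]_q$ and meets it trivially. We call $\Delta=\langle\Gamma,K\rangle$ a \newword{germ extension} of $\Gamma$ at~$q$.
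\end{definition}

For each $n$, an element $k\in K$ is the product of its \newword{$n$-head}, supported outside $N_n$, and its \newword{$n$-tail}, supported in~$N_n$. The head lies in $\Gamma$, since $\Gamma$ is full.

\begin{lemma}\label{lem:germ}
The group $\Delta$ is full and has the same orbits as\/~$\Gamma$. Its germ groups off the orbit of $q$ are those of\/ $\Gamma$, and\/ $[\Delta]_q=[K]_q\rtimes[\Gamma]_q$.
\end{lemma}
\begin{proof}
Every germ of an element of $\Delta$ is a product of germs from $\Gamma$ and elements of~$[K]_q$. This gives the claims about orbits and germs. Suppose $f$ is locally in~$\Delta$. By compactness, $f$ is locally in $\Gamma$ except at finitely many points~$\gamma_iq$, where $\gamma_i\in\Gamma$. At $\gamma_iq$ its germ is that of an element of $\Gamma\gamma_ik_i\gamma_i^{-1}$, for some $k_i\in K$. Replace the $k_i$ by tails so small that the elements $\gamma_ik_i\gamma_i^{-1}$ are supported in disjoint neighborhoods of the points~$\gamma_iq$. Multiplying $f$ on the right by their inverses gives an element of~$\Gamma$.
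\end{proof}

\begin{lemma}\label{lem:germdecidable}
Suppose\/ $\Gamma$ is decidable, and that $K$ has a generating sequence that satisfies \textup{(D1)}, has recursively enumerable relations, and whose heads can be computed as words in\/~$\Gamma$. Suppose the $N_n$ can be computed, and that\/ $[\Gamma]_q$ is generated by the germ of an element $t$, possibly trivial, with $kt=tk$ on $N_0$ for all $k\in K$. Then $\Delta$ is decidable, uniformly in these data.
\end{lemma}
\begin{proof}
Take the local relations of $\Gamma$, the relations of $K$, the relations $kt=tk$ on $N_0$, and the relations saying that each generator agrees with its $n$-head outside~$N_n$. By Lemma~\ref{lem:local} it suffices to show that these are complete.

Suppose $w$ is the identity near~$x$. Replace each letter from $K$ that is applied at a point other than $q$ by a head. If no letters from $K$ remain, we are done. Otherwise, conjugate $w$ so that $x=q$. Each maximal subword from $\Gamma$ then fixes $q$, and can be replaced by a power of~$t$. Collecting terms gives $kt^j$ with $k\in K$. Since this has trivial germ at $q$, we have $k=1$ and $t^j$ has trivial germ at~$q$.
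\end{proof}

\subsection*{Relations}
Let $\Gamma^0$ be the group of elements of $\Gamma$ that are the identity near~$q$. It is the union of the groups $\Gamma(\C\setminus N_n)$, each of which is normalized by~$K$. Fix $v\in V$ with $vN_0\cap N_0=\emptyset$.

\begin{proposition}\label{prop:relations}
Suppose a subgroup $J\le\Gamma$ fixes $q$, normalizes $K$, and maps onto\/~$[\Gamma]_q$. Then $\Delta$ is the quotient of\/ $\Gamma*K$ by the relations that describe
\begin{enumerate}
\item[\normalfont(a)] the conjugation action of $K$ on\/ $\Gamma^0$,\smallskip
\item[\normalfont(b)] the conjugation action of $J$ on $K$, and\smallskip
\item[\normalfont(c)] the fact that $K$ commutes with $vKv^{-1}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\widetilde\Delta$ be this quotient. It surjects onto $\Delta$ and contains~$\Gamma$. By (a), the set $\Gamma^0K$ is a subgroup of $\widetilde\Delta$, and by considering germs at $q$ we see that it embeds in~$\Delta$. By (b), it is normalized by $\Gamma^0J$, which is the stabilizer of $q$ in~$\Gamma$. Hence for $x=\gamma q$ the subgroup $\Delta_x=\gamma\Gamma^0K\gamma^{-1}$ of $\widetilde\Delta$ depends only on~$x$. It embeds in $\Delta$, so we may treat its elements as homeomorphisms. It contains every element of $\Gamma$ that is the identity near~$x$. Each of its elements is such an element of $\Gamma$ times the $\gamma$-conjugate of an arbitrarily small tail.

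We claim that $f\in\Delta_x$ and $f'\in\Delta_{x'}$ commute in $\widetilde\Delta$ if they are supported in disjoint clopen neighborhoods of $x$ and~$x'$. If $f'\in\Gamma$ this holds because both lie in $\Delta_x$, and similarly if $f\in\Gamma$. So it suffices to show that, if $\gamma q\ne q$ and $n$ is large, then $n$-tails commute with $\gamma$-conjugates of $n$-tails. For $\gamma=v$ this follows from (a) and (c), which show that $\langle K,\Gamma(N_0)\rangle$ commutes with its conjugate by~$v$. In general, for large $n$, fullness gives $\delta\in\Gamma$ such that both $\delta$ and $\gamma^{-1}\delta v$ are the identity on~$N_n$. These two elements commute with $n$-tails. Conjugating the case of $v$ by $\delta$ proves the claim.

Now consider the elements $\gamma f_1\cdots f_m$ with $\gamma\in\Gamma$, where the $f_i\in\Delta_{x_i}$ are supported in disjoint clopen neighborhoods of the~$x_i$. By the claim we can reorder the $f_i$, and we can shrink the neighborhoods at the cost of changing~$\gamma$. This set of elements is closed under right multiplication by~$\Gamma$. To multiply by $k\in K$, choose $n$ such that $N_n$ contains no $x_i$ other than~$q$. This remains true after multiplying by the $n$-head of~$k$. Shrink the neighborhoods of the $x_i\ne q$ until they miss $N_n$, and shrink that of $q$, if present, into~$N_n$. The $n$-tail of $k$ can then be merged with the factor at $q$, or appended as a new factor. Thus every element of $\widetilde\Delta$ has the given form.

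If $\gamma f_1\cdots f_m$ is trivial in $\Delta$, then the germ of $f_i$ at $x_i$ lies in~$[\Gamma]_{x_i}$. It is therefore trivial, and $f_i\in\Gamma$. So the element lies in $\Gamma$, which embeds in~$\Delta$.
\end{proof}

\section{Generators and the multiplier}\label{sec:multiplier}

Let $L_0$ be as in Corollary~\ref{cor:base}. We first remove its homology in low degrees, using Mather's infinite repetition trick~\cite{mather}. All homology has integer coefficients.

\begin{proposition}\label{prop:L}
There is a decidable full simple group $L\ge L_0$ with $H_2(L)=0$, which has the same orbits as $L_0$ and the same germ groups off the orbits of the~$q_k$.
\end{proposition}
\begin{proof}
Suppose $L_k$ has been constructed. Write $u=u_k$ and $U_k=u\C\setminus u^2\C$, and choose $t\in V$ that agrees with $x\mapsto ux$ on~$u\C$. For $\gamma\in L_k(U_k)$, let $\eta(\gamma)$ act as $t^n\gamma t^{-n}$ on $t^nU_k$ for every $n\ge0$, and as the identity elsewhere. Then $\eta$ is a homomorphism, and
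\begin{equation}\label{eq:swindle}
\eta(\gamma)=\gamma\cdot t\,\eta(\gamma)\,t^{-1}.
\end{equation}
Adjoining the image of $\eta$ gives a germ extension $L_{k+1}$ of $L_k$ at $q_k$, with $N_n=u^{n+1}\C$. Indeed, earlier steps have not changed the germ group at $q_k$, which is generated by $t$, and $t$ commutes with each $\eta(\gamma)$ on~$N_0$. By Lemmas~\ref{lem:germ} and~\ref{lem:germdecidable}, the union $L=\bigcup L_k$ is full and decidable, with the stated orbits and germs.

By \eqref{eq:swindle}, each element of $L_k(U_k)$ is a commutator in~$L$. Corollary~\ref{cor:fullsimple} shows that $L$ is perfect, and hence simple.

The two factors in \eqref{eq:swindle} lie in $L(U_k)$ and $L(u^2\C)$. These groups are perfect, so the second homology of their product is the direct sum of their second homology groups. Hence, as maps $H_2(L_k(U_k))\to H_2(L)$, we have $\eta_*=\iota_*+\eta_*$, where $\iota$ is the inclusion. So $\iota_*=0$. Conjugating by $V$ and taking the union over $k$, we find that $H_2(L(U))\to H_2(L)$ is zero for every proper clopen set~$U$.

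The universal central extension of $L$ therefore splits over each such~$L(U)$. Splittings over perfect groups are unique, so these splittings are compatible. By Lemma~\ref{lem:amalgam}(2) the extension splits over $L$, and thus $H_2(L)=0$.
\end{proof}

Next we pack all of $L$ into finitely many elements, in the manner of B.~H.~Neumann and H.~Neumann~\cite{neumann}.

\begin{proposition}\label{prop:Gamma}
There is a finitely generated decidable full simple group\/ $\Gamma\ge L$ such that $H_2(\Gamma)$ is finite and\/ $[\Gamma]_p=H$.
\end{proposition}
\begin{proof}
Enumerate $L$ as $g_0,g_1,\dots$. We can compute a strictly decreasing sequence of cones such that $g_n$ either is the identity on the $n$th cone or moves it off itself. Their intersection is a computable point $q$ with $[L]_q=1$. In particular $q$ is not in the orbit of~$p$. Let $N_n$ be the cone on the first $n+1$ digits of $q$, so that $E_n=N_n\setminus N_{n+1}$ is also a cone.

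Fix a subgroup $\Alt(5)\le V$. Let $a\in\Alt(5)$ act on each $E_n$ as the copy $\lambda_n(a)$ of $g_nag_n^{-1}$ given by prefixing, and trivially elsewhere. This defines a group $K\cong\Alt(5)$, and $\Gamma=\langle L,K\rangle$ is a germ extension at~$q$. By Lemmas~\ref{lem:germ} and~\ref{lem:germdecidable} it is full and decidable, with $[\Gamma]_p=H$. It is generated by perfect groups, so it is simple.

Let $v_n\in V$ exchange $E_n$ with a cone outside $N_0$ and fix everything else. For $a,b\in K$ we have $[[a,v_n],b]=\lambda_n([a,b])$. Hence $\langle V,K\rangle$ contains every $\lambda_n(\Alt(5))$. After conjugating into $0\,\C$, these groups generate $L(0\,\C)$, because $L$ is simple. By Corollary~\ref{cor:fullsimple} we get $\Gamma=\langle V,K\rangle$, which is finitely generated.

Finally, let $Q$ be the universal central extension of $\Gamma$ modulo the image of the finite group~$H_2(K)$. Then $Q\to\Gamma$ splits over $L$ and over~$K$. A homomorphism from a perfect group has at most one lift to a central extension. Applied to the groups $L(\C\setminus N_n)$ and $K$, this shows that the two splittings satisfy the relations of Proposition~\ref{prop:relations}, with $J=1$. So $Q\to\Gamma$ splits. Since $Q$ is perfect, its kernel is trivial, and $H_2(K)\to H_2(\Gamma)$ is surjective.
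\end{proof}

\section{Finite presentability}\label{sec:presentation}

Fix $\Gamma$ as in Proposition~\ref{prop:Gamma}. We will construct a finitely presented germ extension of $\Gamma$ at~$p$.

\subsection*{A family of relations}
Let $S_W$ be a finite generating set for $\Gamma(W)\cong\Gamma$, where $W$ is the cell from Example~\ref{ex:P}. Let $S_P$ be a finite generating set for $P\times P$, and let $S$ be a finite generating set for $\Gamma$ containing both.

Higman's theorem~\cite{higman} says that every finitely generated recursively presented group embeds in a finitely presented group. So there is a finite presentation $\langle\Sigma\mid R\rangle$ with $S_W\subseteq\Sigma$, in which a word in $S_W$ is trivial if and only if it is trivial in~$\Gamma$. Embed $F(\Sigma)$ in $F_2$, and consider Mihailova's subgroup~\cite{mihailova}
\[
M=\{(u,u')\in F(\Sigma)\times F(\Sigma)\mid u=u'\text{ in }\langle\Sigma\mid R\rangle\}\le P.
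\]
It is generated by the finitely many elements $(\sigma,\sigma)$ and $(r,1)$, for $\sigma\in\Sigma$ and $r\in R$. Choose a finite index subgroup $H_0\le H$ of large rank and a surjective homomorphism
\[
H_0\to F(S_W)\times M,\qquad h\mapsto(w_h,\mu_h).
\]
Let $\psi_1(h)=w_h$. Since $H_0$ is free, we can choose a homomorphism $\psi_2\colon H_0\to F(S_P)$ such that $\psi_2(h)$ represents $\bigl((w_h,1),\mu_h\bigr)\in P\times P$. For $s,s'\in S_W$ and $h\in H_0$, define
\[
\rho_{s,s'}(h)=\bigl[\,[\psi_1(h),s],\;\psi_2(h)\,s'\,\psi_2(h)^{-1}\bigr]\in F(S).
\]

\begin{lemma}\label{lem:rho}
Every $\rho_{s,s'}(h)$ is trivial in\/~$\Gamma$. Moreover, there is a finite set $R_0\subseteq F(S)$ of relations of\/ $\Gamma$ with the following property. In any quotient of $F(S)$ in which $R_0$ holds and all the $\rho_{s,s'}(h)$ are central, the elements of $S_W$ satisfy all the relations of\/~$\Gamma(W)$.
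\end{lemma}
\begin{proof}
If $\mu_h\ne(w_h,1)$, then $\psi_2(h)$ moves $W$ off itself, so the two entries of the commutator have disjoint supports. If $\mu_h=(w_h,1)$, then $(w_h,1)\in M$, so $w_h$ is trivial in $\Gamma$ and the first entry is trivial.

Let $R_1$ be a finite set of relations of $\Gamma$ that includes defining relations for $P\times P$, makes the diagonal of $P\times P$ commute with $S_W$, and expresses each element of $S_W$ as a product of commutators in~$F(S_W)$. Let $\Lambda_0$ be the largest quotient of $F(S)$ in which $R_1$ holds and the $\rho_{s,s'}(h)$ are central. The subgroup $\Lambda_W$ generated by $S_W$ is perfect and maps onto~$\Gamma(W)$.

Let $w\in F(S_W)$ be trivial in~$\Gamma$. Then $(w,1)\in M$, so there is an $h$ with $w_h=w$ and $\mu_h=(w,1)$. Now $\psi_2(h)$ lies in the diagonal, so $\rho_{s,s'}(h)=[[w,s],s']$ in~$\Lambda_0$. This is central for all $s,s'\in S_W$, so $w$ lies in the third term of the upper central series of~$\Lambda_W$. In a perfect group this term is the center, by Gr\"un's lemma. Thus $\Lambda_W$ is a perfect central extension of~$\Gamma(W)$. Its kernel is a quotient of $H_2(\Gamma)$, and so is finite. To obtain $R_0$, add to $R_1$ a word for each element of this kernel.
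\end{proof}

\subsection*{The group \texorpdfstring{$\boldsymbol{T}$}{T}}
Let $H$ act on the group of all functions $H\to F(S)$ by $(g\cdot f)(h)=f(hg)$. Let $\Pi$ be the subgroup of functions that are constant on each coset~$H_0h$. It is a finite direct power of $F(S)$ and is $H$-invariant.

Choose a transversal for $H_0$ containing $1$, and extend $\psi_1,\psi_2$ to $H$ by $\psi_i(h\tau)=\psi_i(h)$ for $h\in H_0$ and $\tau$ in the transversal. This also extends each~$\rho_{s,s'}$. Since $\psi_i$ is a homomorphism on $H_0$, we have $g\cdot\psi_i\in\psi_i\Pi$ for all $g\in H$. Hence
\[
K_0=\bigl\langle\Pi,\ \psi_1\Pi\psi_1^{-1},\ \psi_2\Pi\psi_2^{-1}\bigr\rangle
\]
is $H$-invariant. It has a finite generating set $X$, and it contains each function~$\rho_{s,s'}$. Its image $\overline K_0$ in the group of functions $H\to\Gamma$ is generated by three direct powers of $\Gamma$, so it is perfect.

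Write $H=\langle a,b\rangle$. Let $T_0$ be the group with generators $X\cup\{a,b\}$ and the following finitely many relations:
\begin{enumerate}
\item For $x\in X$ and $g\in\{a^{\pm1},b^{\pm1}\}$, a relation equating $gxg^{-1}$ with a word in $X$ that represents $g\cdot x$ in~$K_0$.\smallskip
\item For $s,s'\in S_W$, a relation killing a word in $X$ that represents $\rho_{s,s'}$ in~$K_0$.\smallskip
\item For $x\in X$, a relation of $\overline K_0$ expressing $x$ as a product of commutators.
\end{enumerate}
By Lemma~\ref{lem:rho}, these relations hold in $\overline K_0\rtimes H$.

We now apply the Rips construction~\cite{rips}. Add generators $y_1,y_2$, multiply each relator of $T_0$ by a long word in $y_1,y_2$, and add relators equating each $z^{\pm1}y_iz^{\mp1}$, for $z\in X\cup\{a,b\}$, with a long word in $y_1,y_2$. Also add three long relators in $y_1,y_2$ whose exponent sums are $(l,l)$, $(l+1,l)$, and $(l,l+1)$. The long words can be chosen so that the presentation is~$C'(1/6)$. For example, take independent random positive words of length about $2l$ with prescribed, nearly equal exponent sums; with high probability all pieces have length~$O(\log l)$.

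Call the resulting group~$T$. The subgroup $\langle y_1,y_2\rangle$ is normal, with quotient~$T_0$. The subgroup $K=\langle X,y_1,y_2\rangle$ is also normal, and $T=K\rtimes H$. The three extra relators kill $y_1$ and $y_2$ in the abelianization of $K$, and the relators from (3) then kill $X$, so $K$ is perfect. Write $\bar k\colon H\to\Gamma$ for the image of $k\in K$ in~$\overline K_0$. By Example~\ref{ex:D}, there is an embedding $j\colon T\to D\le\Gamma$.

\subsection*{The group \texorpdfstring{$\boldsymbol{\Delta}$}{Delta}}
Let $E$ be a cell for the action of~$H$. Then $\C$ is the disjoint union of the cells $hE$ for $h\in H$, the point $p$ to which they converge, and a non-empty clopen set $Y$ on which $H$ is trivial. Partition $E$ into non-empty clopen sets $E'$ and $E''$, and let $\ell\colon\Gamma\to\Gamma(E')$ and $\ell'\colon\Gamma\to\Gamma(E'')$ be isomorphisms given by taking copies. Define an injective homomorphism
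\[
\pi\colon K\to\Gamma(E),\qquad \pi(k)=\ell\bigl(\bar k(1)\bigr)\,\ell'\bigl(j(k)\bigr).
\]
Let $k\in K$ act on the cell $h^{-1}E$ as $h^{-1}\pi(hkh^{-1})\,h$, and trivially on $Y\cup\{p\}$. Together with the given action of $H$, this defines an action of $T=K\rtimes H$ on~$\C$.

Each non-trivial element of $K$ acts non-trivially on every cell, so it has non-trivial germ at~$p$. Moreover $K$ preserves every cell, whereas $H=[\Gamma]_p$ permutes the cells freely. Thus $\Delta=\langle\Gamma,K\rangle$ is a germ extension of $\Gamma$ at $p$, where $N_n$ is the complement of $Y$ and the first $n$ cells. It is finitely generated and full. It is generated by two perfect groups, so it is simple by Corollary~\ref{cor:fullsimple}.

\begin{proposition}\label{prop:fp}
The group $\Delta$ is finitely presented.
\end{proposition}
\begin{proof}
Write $\Delta$ as the direct limit of a sequence of surjections $\Delta^{(1)}\to\Delta^{(2)}\to\cdots$ of finitely presented groups. Say that a subgroup \newword{lifts} if its inclusion into $\Delta$ factors through some~$\Delta^{(m)}$. Finitely presented subgroups lift. Given preimages of finitely many elements of $\Delta$, any finitely many relations among those elements hold among the preimages once $m$ is large. In particular, two lifts of a finitely generated subgroup eventually agree. We will show that $\Delta$ itself lifts. It is then a retract of a finitely presented group, and so is finitely presented.

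\smallskip\noindent\emph{Step 1: $\ell(\Gamma(W))$ lifts.}
Lift $T$, and choose preimages of the elements $\ell(s)$ for $s\in S$. The latter generate a subgroup $\Lambda\le\Delta^{(m)}$, which we regard as a quotient of~$F(S)$. In $\Delta$, each $k\in K$ acts on $\ell(\Gamma)$ as conjugation by $\ell(\bar k(1))$. So for large $m$ the following hold: $\Lambda$ satisfies $R_0$, the lifts of $y_1,y_2$ centralize $\Lambda$, and the lift of each $x\in X$ acts on $\Lambda$ as conjugation by the word~$x(1)$.

Conjugation therefore gives a homomorphism $\varepsilon\colon K\to\Lambda/Z(\Lambda)$. We claim that
\[
\varepsilon(hy_ih^{-1})=1\qquad\text{and}\qquad\varepsilon(hxh^{-1})=x(h)
\]
for all $h\in H$ and $x\in X$. This holds for $h=1$. Suppose it holds for $h$, and let $g\in\{a^{\pm1},b^{\pm1}\}$. In $T$, the element $gy_ig^{-1}$ is a word in $y_1,y_2$. The element $gxg^{-1}$ is such a word times a word in $X$ representing $g\cdot x$ in~$K_0$. Since $(g\cdot x)(h)=x(hg)$, the claim holds for $hg$, and hence for all of~$H$.

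Conjugate the relators of $T$ coming from (2) by $h$, and apply~$\varepsilon$. By the claim, every $\rho_{s,s'}(h)$ is central in~$\Lambda$. Lemma~\ref{lem:rho} now shows that $\ell(\Gamma(W))$ lifts.

\smallskip\noindent\emph{Step 2: $\Gamma$ lifts.}
The group $\ell(\Gamma(W))$ equals $\Gamma(U)$ for a non-empty proper clopen set~$U$. All such subgroups are conjugate, so they all lift. The pairwise intersections of the three subgroups in Lemma~\ref{lem:amalgam}(2) are isomorphic to $\Gamma$, and hence finitely generated. For large $m$ the three lifts agree on these intersections, so they extend to a lift of~$\Gamma$.

\smallskip\noindent\emph{Step 3: $\Delta$ lifts.}
We check that the lifts of $\Gamma$ and $K$ eventually satisfy the relations of Proposition~\ref{prop:relations}, with $J=H$. For large $m$ the lifts of $\Gamma$ and $T$ agree on $H$, which gives~(b). Since $K$ is finitely generated, (c) also holds for large~$m$.

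The group $\Gamma(Y\cup E)$ is finitely generated and normalized by $K$, so for large $m$ the relations (a) hold on this subgroup of~$\Gamma^0$. Conjugating by $H$ and using (b), they hold on every $\Gamma(Y\cup hE)$, for the same~$m$. These groups generate $\Gamma^0$ by Lemma~\ref{lem:amalgam}(1). So (a) holds, and $\Delta$ lifts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We saw in Section~\ref{sec:decidable} that (2) implies~(1). Conversely, let $G$ be a countable group that is conjugate to a decidable group. By Corollary~\ref{cor:base} and Propositions~\ref{prop:L} and~\ref{prop:Gamma}, there is a homeomorphism $\theta$ with
\[
\theta G\theta^{-1}\le L_0\le L\le\Gamma\le\Delta.
\]
The group $\Delta$ is simple and contains $V$, and it is finitely presented by Proposition~\ref{prop:fp}. So $\theta^{-1}\Delta\theta$ is the required overgroup of~$G$.
\end{proof}

\begin{thebibliography}{BBMZ25}

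\bibitem[Ago13]{agol}
I.~Agol.
The virtual Haken conjecture.
\emph{Doc. Math.}, 18:1045--1087, 2013.
With an appendix by Agol, D.~Groves, and J.~Manning.

\bibitem[AH93]{abelsholz}
H.~Abels and S.~Holz.
Higher generation by subgroups.
\emph{J. Algebra}, 160:310--341, 1993.

\bibitem[BBM20]{raags}
J.~Belk, C.~Bleak, and F.~Matucci.
Embedding right-angled Artin groups into Brin--Thompson groups.
\emph{Math. Proc. Cambridge Philos. Soc.}, 169:225--229, 2020.

\bibitem[BBMZ23]{hyperbolic}
J.~Belk, C.~Bleak, F.~Matucci, and M.~C.~B. Zaremsky.
Hyperbolic groups satisfy the Boone--Higman conjecture.
arXiv:2309.06224.

\bibitem[BBMZ25]{survey}
J.~Belk, C.~Bleak, F.~Matucci, and M.~C.~B. Zaremsky.
Progress around the Boone--Higman conjecture.
\emph{EMS Surv. Math. Sci.}, 2025. doi:10.4171/EMSS/101.

\bibitem[BH74]{boonehigman}
W.~W. Boone and G.~Higman.
An algebraic characterization of groups with soluble word problem.
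\emph{J. Austral. Math. Soc.}, 18:41--53, 1974.

\bibitem[BHM24]{germs}
J.~Belk, J.~Hyde, and F.~Matucci.
Finite germ extensions.
arXiv:2407.03149.

\bibitem[BZ22]{belkzaremsky}
J.~Belk and M.~C.~B. Zaremsky.
Twisted Brin--Thompson groups.
\emph{Geom. Topol.}, 26:1189--1223, 2022.

\bibitem[GNS00]{gns}
R.~I. Grigorchuk, V.~V. Nekrashevych, and V.~I. Sushchanskii.
Automata, dynamical systems, and groups.
\emph{Proc. Steklov Inst. Math.}, 231:128--203, 2000.

\bibitem[Hig61]{higman}
G.~Higman.
Subgroups of finitely presented groups.
\emph{Proc. Roy. Soc. London Ser. A}, 262:455--475, 1961.

\bibitem[Kuz58]{kuznetsov}
A.~V. Kuznetsov.
Algorithms as operations in algebraic systems.
\emph{Uspekhi Mat. Nauk}, 13(3):240--241, 1958.

\bibitem[Mat71]{mather}
J.~N. Mather.
The vanishing of the homology of certain groups of homeomorphisms.
\emph{Topology}, 10:297--298, 1971.

\bibitem[Mih58]{mihailova}
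K.~A. Mihailova.
The occurrence problem for direct products of groups.
\emph{Dokl. Akad. Nauk SSSR}, 119:1103--1105, 1958.

\bibitem[NN59]{neumann}
B.~H. Neumann and H.~Neumann.
Embedding theorems for groups.
\emph{J. London Math. Soc.}, 34:465--479, 1959.

\bibitem[Ope26a]{openai1}
OpenAI.
Finite algebraic envelopes and the Boone--Higman conjecture.
Preprint, 2026. \url{https://github.com/openai/math}.

\bibitem[Ope26b]{openai2}
OpenAI.
Simple $\F_\infty$ overgroups of groups with decidable word problem.
Preprint, 2026. \url{https://github.com/openai/math}.

\bibitem[Rip82]{rips}
E.~Rips.
Subgroups of small cancellation groups.
\emph{Bull. London Math. Soc.}, 14:45--47, 1982.

\bibitem[R\"ov99]{roever}
C.~E. R\"over.
Constructing finitely presented simple groups that contain Grigorchuk groups.
\emph{J. Algebra}, 220:284--313, 1999.

\bibitem[Sco84]{scott}
E.~A. Scott.
A construction which can be used to produce finitely presented infinite simple groups.
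\emph{J. Algebra}, 90:294--322, 1984.

\bibitem[SW19]{szymikwahl}
M.~Szymik and N.~Wahl.
The homology of the Higman--Thompson groups.
\emph{Invent. Math.}, 216:445--518, 2019.

\bibitem[Wis04]{wise}
D.~T. Wise.
Cubulating small cancellation groups.
\emph{Geom. Funct. Anal.}, 14:150--214, 2004.

\end{thebibliography}

\end{document}
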